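\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mm}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
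\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}

\title{Abundance over excellent schemes of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30; Secondary 13B40, 13F40}
\keywords{Abundance, good minimal models, log canonical pairs, excellent schemes, N\'eron desingularization}

\begin{document}

\begin{abstract}
We show that abundance for complex varieties implies abundance, and the existence of good minimal models, for log canonical pairs over excellent schemes of equal characteristic zero. Since the complex case is now known, so are these statements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper a \emph{base} is a Noetherian excellent $\Qq$-scheme that admits a dualizing complex. Varieties over a field of characteristic zero are bases. So are the spectra of complete local Noetherian $\Qq$-algebras, of local rings of complex analytic spaces, and of affinoid algebras over non-archimedean fields of characteristic zero. The minimal model program (MMP) predicts the following over any base.

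\begin{conj}[Good minimal models]\label{conj:gmm}
Let $(X,B)$ be a log canonical (lc) pair that is projective over a base $U$. Then $(X,B)/U$ has a good minimal model or a Mori fiber space.
\end{conj}

For $U=\Spec\CC$, Liu \cite[Theorem 1.1]{Liu26} deduced Conjecture~\ref{conj:gmm} from the non-vanishing conjecture for smooth projective varieties. OpenAI \cite{Ope26} proved non-vanishing and log abundance; see also Cao--P\u{a}un \cite{CP26}. The case where $U$ is a complex quasi-projective variety and $B$ has real coefficients is \cite[Theorem 1.1]{HJL26}. For complex analytic and K\"ahler counterparts we refer to \cite{Fuj25,EH24,HL26}.

Over a general base, the closest earlier work is that of Lyu--Murayama \cite{LM22}. They prove finite generation for klt pairs, and establish the MMP with scaling for klt pairs in the range of \cite{BCHM10}. To our knowledge, neither abundance nor the existence of lc flips was known in arbitrary dimension, even over $\CC[[x_1,\dots,x_n]]$. We prove the conjecture in full.

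\begin{thm}\label{thm:main}
Let $(X,B)$ be an lc pair with real coefficients that is projective over a base $U$. Then $(X,B)/U$ has a good minimal model or a Mori fiber space. Moreover:
\begin{enumerate}
\item If $K_X+B$ is nef$/U$, then it is semi-ample$/U$.
\item If $X$ is $\Qq$-factorial, then such a model is reached in finitely many steps by a $(K_X+B)$-MMP$/U$ with scaling of a suitable ample$/U$ $\Rr$-divisor, and it is $\Qq$-factorial.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} follows from a finite generation theorem which requires no bigness and no klt assumption.

\begin{thm}\label{thm:fg}
Let $\pi\colon X\to U$ be a projective morphism from a normal integral scheme to a base. For $1\le i\le r$, let $(X,\Delta_i)$ be an lc pair with rational coefficients and let $M_i$ be a semi-ample$/U$ $\Qq$-divisor. Then
\[
\bigoplus_{n\in\NN^r}\pi_*\OO_X\Big(\Big\lfloor\sum_i n_i(K_X+\Delta_i+M_i)\Big\rfloor\Big)
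\]
is a finitely generated $\OO_U$-algebra.
\end{thm}

We do not reprove the complex case. It is the input of our argument (Theorem~\ref{thm:complex}), and it is the only result from 2026 that we use.

\subsection*{Structure of the paper}
Section~\ref{sec:sketch} outlines the argument, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:lifting} proves a base change theorem for log pluricanonical sections on complex varieties. Section~\ref{sec:algebraization} uses it to obtain finite generation over local rings, and Section~\ref{sec:global} passes to an arbitrary base. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:main}. Section~\ref{sec:applications} contains applications, and Section~\ref{sec:remarks} says what is left open.

\section{Sketch of the proof of the main theorems}\label{sec:sketch}

\subsection*{Reduction to a power series ring.}
Finite generation over a local ring can be checked after a log resolution and after completion. So suppose that $X$ is regular, that the boundary is simple normal crossing (snc), and that $X$ is projective over $R=k[[x_1,\dots,x_n]]$. By Popescu's theorem \cite{Pop86}, $R$ is a filtered colimit of smooth $\Qq$-algebras. Hence $X=Y\times_AR$ for a scheme $Y$ that is projective over one such algebra $A$. Approximation has been used in the MMP before, for example over one-dimensional bases in \cite{KNX18}.

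\subsection*{The difficulty.}
The scheme $Y$ has a good minimal model over $A$. However, $A\to R$ is far from flat, because $A$ contains the coefficients of the equations of $X$ and usually has much larger dimension than $R$. Flipping loci of $Y$ can meet $X$ in excess dimension, and $X$ might have pluricanonical sections that do not come from $Y$. Any one section comes from a larger algebra $A'$, but then the minimal model has to be chosen again.

\subsection*{Transversality replaces flatness.}
The regularity of $X$ forces $\Spec A'\to\Spec A$ to be transversal to $Y$ and to its boundary strata. We show that a transversal base change creates no new log pluricanonical sections (Theorem~\ref{thm:basechange}). Thus a single algebra $A$ accounts for the sections of $X$ in all degrees.

This base change theorem is a form of invariance of plurigenera for families whose fibers need not be proper. Deducing such invariance from the MMP goes back to Nakayama \cite{Nak86}. Our proof adapts the treatment of the boundary by Hacon--M\textsuperscript{c}Kernan--Xu \cite[Lemma 3.1 and Theorem 4.2]{HMX18}, who consider projective log smooth families.

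\subsection*{From rings to models.}
A finitely generated multigraded ring gives a chamber decomposition, as in \cite{ELMNP06,CL13,KKL16}. The models attached to the chambers spread out from a local ring to an open set, which gives Theorem~\ref{thm:fg}. Following a general half-line through the chambers then gives Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs}

We follow the terminology of \cite{KM98}. A \emph{pair} $(X,B)/U$ consists of a projective morphism $\pi\colon X\to U$ from a normal integral scheme to a base, and an $\Rr$-divisor $B\ge0$ such that $K_X+B$ is $\Rr$-Cartier. Canonical divisors are defined by applying $\pi^!$ to a fixed dualizing complex on $U$. We write $a(E,X,B)$ for the log discrepancy.

Bigness and pseudo-effectivity over $U$ refer to the generic fiber of $X\to\pi(X)$. An $\Rr$-divisor is \emph{semi-ample}$/U$ if it is a non-negative combination of Cartier divisors that are globally generated over $U$. A \emph{contraction} is a projective morphism $f\colon X\to Z$ with $f_*\OO_X=\OO_Z$.

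The following hold over any base and are used freely: projective log resolutions exist \cite{Tem08,Tem18}; the negativity lemma holds; $N^1(X/U)_\Rr$ has finite dimension $\rho(X/U)$; and Kleiman's criterion holds. See \cite{LM22} for the last three.

\begin{defn}
Let $\phi\colon X\dashrightarrow X'$ be a birational map of normal integral schemes projective over $U$, and let $p\colon W\to X$, $q\colon W\to X'$ resolve it. For an $\Rr$-Cartier divisor $D$, we call $\phi$ \emph{$D$-negative} if it extracts no divisor, $\phi_*D$ is $\Rr$-Cartier, and $p^*D-q^*\phi_*D$ is effective and contains the strict transform of every divisor contracted by $\phi$.

Suppose that $\phi$ is $(K_X+B)$-negative, and put $B'=\phi_*B$. Then $(X',B')$ is a \emph{good minimal model} of $(X,B)/U$ if $K_{X'}+B'$ is semi-ample$/U$. A contraction $X'\to Z$ over $U$ is a \emph{Mori fiber space} of $(X,B)/U$ if its generic fiber has positive dimension, $\rho(X'/Z)=1$, and $-(K_{X'}+B')$ is ample$/Z$.
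\end{defn}

Negative maps compose, and they preserve log canonicity.

\begin{lem}\label{lem:picard}
Let $W_0\to X$ be a projective resolution. If $X\dashrightarrow X'$ extracts no divisor and contracts $e$ prime divisors, then $\rho(X'/U)+e\le\rho(W_0/U)$.
\end{lem}

\begin{proof}
Let $p\colon W\to W_0$ and $q\colon W\to X'$ be a common resolution. Let $D$ be $\Rr$-Cartier on $X'$, and let $E$ be a combination of the strict transforms on $W_0$ of the contracted divisors. Suppose that $G=p_*q^*D+E\equiv_U0$. Then $p^*G-q^*D$ is $q$-exceptional and $q$-numerically trivial, hence zero. So $D\equiv_U0$ and $E=0$, and the inequality follows.
\end{proof}

\subsection{Results over the complex numbers}

\begin{thm}[{\cite[Theorem 1.1]{HJL26}; see also \cite{Ope26,Liu26}}]\label{thm:complex}
Let $(Y,B)$ be a complex lc pair, projective over a quasi-projective variety $T$. If $K_Y+B$ is pseudo-effective$/T$, then $(Y,B)/T$ has a good minimal model. If $K_Y+B$ is nef$/T$, then it is semi-ample$/T$.
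\end{thm}

By \cite[Theorem 1.7]{HH20}, some $(K_Y+B)$-MMP$/T$ therefore terminates, with a good minimal model or a Mori fiber space.

\begin{thm}[{\cite[Theorem 6.3(i)]{Fuj11}}]\label{thm:torsion}
Let $g\colon W\to T$ be a projective morphism of complex varieties with $W$ smooth, and let $\Delta$ be a boundary with snc support. Let $F$ be a Cartier divisor such that $F-(K_W+\Delta)$ is semi-ample$/T$. Then the support of any non-zero local section of $R^ig_*\OO_W(F)$ contains, locally, the image of $W$ or of a stratum of $\lfloor\Delta\rfloor$.
\end{thm}

\begin{defn}
Let $Y$ be regular and let $G=\sum G_j$ be a reduced snc divisor, where the $G_j$ are regular but possibly disconnected. A line bundle $L$ is \emph{$G$-adjoint of weight $m\ge1$} if
\[
L\cong\omega_Y^{\otimes m}\Big(\sum c_jG_j\Big)\otimes\Mm
\]
with integers $0\le c_j\le m$ and a globally generated line bundle $\Mm$.
\end{defn}

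Tensor products of $G$-adjoint bundles are $G$-adjoint. So are their twists by line bundles pulled back from an affine scheme. For line bundles $L_1,\dots,L_r$ and $n\in\NN^r$ we put $L^n=\bigotimes_iL_i^{\otimes n_i}$.

\begin{lem}\label{lem:complexfg}
Let $Y$ be smooth over $\Qq$ and projective over an affine $\Qq$-variety $T$. Let $L_1,\dots,L_r$ be $G$-adjoint of the same weight $m$. Then $\bigoplus_{n\in\NN^r}H^0(Y,L^n)$ is a finitely generated $\OO(T)$-algebra.
\end{lem}

\begin{proof}
We use the projective bundle from the proof of \cite[Corollary 1.1.9]{BCHM10}. We may extend scalars to $\CC$ and assume that $Y$ is connected. By Bertini's theorem, $L_i\cong\OO_Y(m(K_Y+B_i))$, where $(Y,B_i)$ is lc and log smooth and $mB_i$ is integral.

Let $h\colon P=\PP\big(\bigoplus_i\OO_Y(mB_i)\big)\to Y$ have tautological class $\xi$ and coordinate hyperplanes $T_i\sim\xi-mh^*B_i$. Then $K_P+\sum T_i\sim h^*K_Y$. Let $\mathfrak d\subset|\xi|$ be spanned by the divisors $T_i+mh^*B_i$.

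For a prime divisor $E$ over $P$, choose $i$ such that $T_i$ does not contain the center of $E$. This is possible as $\bigcap T_i=\emptyset$. Since $(P,\sum_jT_j+h^*B_i)$ is lc,
\[
\ord_E\mathfrak d\le m\ord_E(h^*B_i)\le m\cdot a\Big(E,P,\sum_jT_j\Big).
\]
So $(P,\Gamma)$ is lc for $\Gamma=\sum T_j+\frac1mH$ with $H\in\mathfrak d$ general. We have $m(K_P+\Gamma)\sim\xi+mh^*K_Y$. The section ring of this divisor is the ring in the statement, and it is finitely generated by Theorem~\ref{thm:complex}.
\end{proof}

\subsection{Chambers}

The next lemma is known for varieties \cite{ELMNP06,CL13,KKL16}. We include a proof that works over a base.

\begin{lem}\label{lem:chambers}
Let $\pi\colon X\to U$ be a projective morphism from a normal integral scheme to a base. Let $D_1,\dots,D_r$ be Cartier divisors, and write $D(t)=\sum t_iD_i$. Assume that $\bigoplus_{n\in\NN^r}\pi_*\OO_X(D(n))$ is finitely generated. Let $\Cc\subset\Rr^r_{\ge0}$ be the cone spanned by the degrees of its non-zero pieces.

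Then $\Cc$ is rational polyhedral and contains every $t\in\Rr^r_{\ge0}$ with $D(t)$ big$/U$. There are a finite rational simplicial fan with support $\Cc$, a projective birational morphism $p\colon W\to X$ with $W$ normal, and decompositions into $\Rr$-Cartier divisors
\[
p^*D(t)=P(t)+N(t),\qquad N(t)\ge0\qquad(t\in\Cc),
\]
which are linear on each cone of the fan and satisfy the following.
\begin{enumerate}
\item If $D(t)$ is ample$/U$, then $N(t)=0$. If $N(t)=0$, then $D(t)$ is semi-ample$/U$.
\item Each cone $\tau$ determines a contraction $q_\tau\colon W\to X_\tau$ over $U$. For $t\in\tau$, the divisor $P(t)$ is $\Rr$-linearly equivalent to the pullback of a semi-ample$/U$ divisor on $X_\tau$, which is ample$/U$ if $t$ is in the relative interior $\tau^\circ$. If $\sigma$ is a face of $\tau$, then $q_\sigma$ factors through $q_\tau$.
\item Suppose that $D(t)$ is big$/U$ for some $t\in\tau^\circ$. Then $q_\tau$ is birational and $\phi_\tau\colon X\dashrightarrow X_\tau$ extracts no divisor. For all $t\in\tau$, the divisor $N(t)$ is $q_\tau$-exceptional and $P(t)=q_\tau^*\phi_{\tau*}D(t)$.
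\end{enumerate}
\end{lem}

\begin{proof}
Let $n_1,\dots,n_e\ne0$ be the degrees of non-zero pieces that generate the algebra over its degree zero part. They span $\Cc$, so $\Cc$ is closed. It contains all rational, hence all, $t\ge 0$ with $D(t)$ big.

Let $\fb_n$ be the relative base ideal of $D(n)$. Then $\fb_n$ is the sum of the ideals $\prod_j\fb_{n_j}^{\lambda_j}$ over all $\lambda\in\NN^e$ with $\sum\lambda_jn_j=n$. For a prime divisor $E$ over $X$ and $t\in\Cc$, put
\[
o_E(t)=\min\Big\{\sum\lambda_j\ord_E\fb_{n_j}\ :\ \lambda\in\Rr_{\ge0}^e,\ \sum\lambda_jn_j=t\Big\}.
\]
This function is convex, and $\ord_E\fb_n\ge o_E(n)$. The minimum is attained at some $\lambda$ supported on linearly independent $n_j$. So for rational $t$ and sufficiently divisible $k$, we have $\ord_E\fb_{kt}=k\,o_E(t)$ for all $E$ at once.

Choose the fan so that every cone spanned by linearly independent $n_j$ is a union of its cones. Given $\tau$ and $t\in\tau^\circ$, an optimal $\lambda$ as above provides a linear function on $\tau$ that is at least $o_E$ and agrees with it at $t$. By convexity, $o_E$ is linear on $\tau$.

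Fix a sufficiently divisible $k$, and choose $W$ so that $\fb_{kn}\OO_W$ is invertible for each primitive ray generator $n$. Put $N(t)=\sum_{E\subset W}o_E(t)E$. Then $kP(n)$ is globally generated over $U$ for these $n$.

If $D(t)$ is ample, then $N$ vanishes at the rational points near $t$, hence at $t$. If $N(t)=0$ and $t\in\tau^\circ$, then $\fb_{kn}=\OO_X$ for each ray generator $n$ of $\tau$. This proves (1). For (2), let $q_\tau$ be the Stein factorization of the product of the morphisms defined by $kP(n)$, where $n$ runs over the ray generators of $\tau$.

In (3), we may take $t\in\tau^\circ$ integral and so divisible that $P(t)=q_\tau^*H$ with $H$ ample and Cartier. For all $l\geq 1$, the divisors $lP(t)$ and $lD(t)$ have the same sections, so $q_\tau$ is birational. Let $E\subset W$ be $p$-exceptional or a component of $N(t)$. Then $lP(t)+E$ also has the same sections as $lP(t)$. Taking $l\gg0$ gives $q_{\tau*}\OO_W(E)=\OO_{X_\tau}$, so $E$ is $q_\tau$-exceptional. Since $\Supp N(t')\subset\Supp N(t)$ for all $t'\in\tau$, (3) follows.
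\end{proof}

\section{Lifting sections along a transversal base change}\label{sec:lifting}

A \emph{stratum} of an snc divisor is an irreducible component of an intersection of one or more of its components.

\begin{lem}\label{lem:toroidal}
Let $G$ be a reduced snc divisor and $D\ge0$ a $\Qq$-divisor on a smooth complex variety $S$. Then there is a composition $\mu\colon S'\to S$ of blow-ups of strata such that $\mu^*D$ is supported on $G'=\mu^{-1}(G)$ near the generic point of every stratum of $G'$.
\end{lem}

\begin{proof}
We may assume that $D$ is integral. At the generic point of a stratum $V$, let $x_1,\dots,x_k$ define the components of $G$ through $V$, and expand a local equation $h$ of $D$ as a power series in the $x_i$. Let $\fa_V$ be the ideal generated by the monomials that occur. Then $h\in\fa_V$, and $v(h)=v(\fa_V)$ for every monomial valuation $v$ centered at $V$.

Each $\fa_V$ extends to a finite sum of ideals of divisors supported on $G$. So blow-ups of strata make all of them invertible \cite{Gow05}. Let $V'$ be a stratum of $G'$, with image $V$. At its generic point, $h=h_0h_1$, where $h_0$ is a monomial generating the pullback of $\fa_V$ and $h_1$ is regular. The order of vanishing along $V'$ is a monomial valuation centered at $V$. It therefore vanishes on $h_1$, so $h_1$ is a unit.
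\end{proof}

\begin{thm}\label{thm:lifting}
Let $f\colon Y\to T$ be a projective morphism from a smooth complex variety to an affine variety. Let $y\in\OO(T)$ be such that $S=\Div(f^*y)$ is a smooth divisor and $S+G$ is a reduced snc divisor. Then
\[
H^0(Y,L)\longrightarrow H^0(S,L|_S)
\]
is surjective for every $G$-adjoint line bundle $L$.
\end{thm}

\begin{proof}
By Bertini's theorem and $S\sim0$, after enlarging $G$ we may assume that $L=\OO_Y(m(K_Y+S+B))$, where $B$ is a boundary supported on $G$ and $mB$ is integral. Put $B_S=B|_S$. We view sections as rational $m$-canonical forms, so that restriction is the residue.

\medskip\noindent\emph{Step 1. We match the strata of $Y$ and $S$.}
The cokernel is a coherent sheaf on $T$. So we may work on an \'etale neighborhood of a closed point $t$ with $y(t)=0$, and treat the components of $Y$ separately. For a proper scheme over a henselian local ring, the connected components correspond to those of the closed fiber. We may therefore assume that each $V$, which is $Y$ or a stratum of $G$, meets $f^{-1}(t)$ in a non-empty connected set.

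Shrink $T$ so that every component of every $V\cap S$ meets $f^{-1}(t)$. Then the smooth schemes $V\cap S$ are irreducible. Thus $S$ is irreducible, and $V\mapsto V\cap S$ is a bijection from the strata of $G$ to those of $G|_S$.

Blowing up a stratum $V$ induces the blow-up of $S$ along $V\cap S$, and the pullback of $S$ is its strict transform. The bijection persists, since each new stratum is a blow-up of, or a projective bundle over, an old stratum or $Y$.

\medskip\noindent\emph{Step 2. We adapt the boundary to a given section.}
Fix $0\ne s\in H^0(S,m(K_S+B_S))$, and let $mD$ be its zero divisor. By Step 1, the morphism given by Lemma~\ref{lem:toroidal} for $(S,G|_S,D)$ is induced by a composition $\mu\colon Y'\to Y$ of blow-ups of strata. Write
\[
K_{Y'}+S'+B'=\mu^*(K_Y+S+B),\qquad B'|_{S'}-(\mu|_{S'})^*D=\Theta_{S'}-D',
\]
where $\Theta_{S'},D'\ge0$ have no common component. By the bijection on components, $\Theta_{S'}=\Theta|_{S'}$ for a boundary $\Theta\le\max\{B',0\}$ with $m\Theta$ integral.

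The form $s$ is a section of $m(K_{S'}+\Theta_{S'})$ with zero divisor $mD'$. By Lemma~\ref{lem:toroidal}, $\Supp D'$ contains no stratum of $\Supp\Theta_{S'}$. Since $\mu_*\Theta\le B$, it suffices to lift $s$ to $m(K_{Y'}+S'+\Theta)$. So we may assume that $\Supp D$ contains no stratum of $\Supp B_S$.

It follows that, for every prime divisor $E$ over $S$,
\begin{equation}\label{eq:key}
\ord_ED>0\quad\Longrightarrow\quad a(E,S,B_S)\ge1.
\end{equation}
Indeed, the center of such an $E$ is not a stratum. Near its generic point it lies on a smooth divisor $H$ such that $\Supp B_S+H$ is reduced and snc. Hence $a(E,S,B_S)\ge\ord_EH\ge1$.

\medskip\noindent\emph{Step 3. We follow $s$ along an MMP.}
By Theorem~\ref{thm:complex}, there is a $(K_Y+S+B)$-MMP$/T$
\[
Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_n
\]
ending with a good minimal model or a Mori fiber space. Put $\Lambda_i=K_{Y_i}+S_i+B_i$. The pushforward $S_i$ of $S$ is the divisor of $y$ on $Y_i$. It is non-zero because $Y_i$ and $Y$ have the same image in $T$. So $S_i$ is a prime Cartier divisor birational to $S$. It is normal because $(Y_i,S_i+B_i)$ is dlt. Adjunction gives $\Lambda_i|_{S_i}=K_{S_i}+B_{S_i}$ with $B_{S_i}\ge0$.

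On a common resolution $q_i\colon W\to Y_i$, put $N_i=q_0^*\Lambda_0-q_i^*\Lambda_i$. Then $0=N_0\le N_1\le\cdots$, and no $N_i$ contains the strict transform $S_W$ of $S$. For a prime divisor $E$ over $S$, put $\nu_i(E)=\ord_E(N_i|_{S_W})$. Define $D_i$ by requiring that the form $s$ have divisor $m(D_i-B_{S_i})$ on $S_i$. Then $D_i\sim_\Qq\Lambda_i|_{S_i}$, and
\begin{equation}\label{eq:compare}
a(E,S_i,B_{S_i})=a(E,S,B_S)+\nu_i(E),\qquad \ord_ED_i=\ord_ED-\nu_i(E).
\end{equation}
A curve on $Y_i$ that is contracted over $T$ and meets $S_i$ lies in $S_i$. Consequently:
\begin{itemize}
\item[$(*)$] If $D_i\ge0$, then every $\Lambda_i$-negative curve that is contracted over $T$ and meets $S_i$ lies in $\Supp D_i$.
\end{itemize}

We claim that $D_i\ge0$ for all $i$. Assume this for some $i<n$, and let $E$ be a prime divisor on $S_{i+1}$. Suppose that $\nu_{i+1}(E)>\nu_i(E)$. Then the center of $E$ on $S_i$ lies in the exceptional locus of the extremal contraction of $Y_i$, which is covered by $\Lambda_i$-negative curves. By $(*)$, $\ord_ED\ge\ord_ED_i>0$. Now \eqref{eq:key} and \eqref{eq:compare} give $a(E,S_{i+1},B_{S_{i+1}})>1$, contradicting $B_{S_{i+1}}\ge0$. So $\nu_{i+1}(E)=\nu_i(E)$, and $\ord_ED_{i+1}=\ord_ED_i\ge0$. The claim follows.

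If $Y_n$ carried a Mori fiber space, then $(*)$ would give $S_n\subset\Supp D_n$, which is absurd. Thus $\Lambda_n$ is semi-ample$/T$.

\medskip\noindent\emph{Step 4. We lift $s$.}
Let $Y^\circ\subset Y_n$ be the open set where $(Y_n,S_n+B_n)$ is log smooth and $Y_n\dashrightarrow Y$ is an open immersion. It contains the generic point of every lc center of $(Y_n,S_n+B_n)$, by the dlt property and \cite[Lemma 3.38]{KM98}. We now choose $W$ to be a log resolution of $(Y_n,S_n+B_n)$ that dominates $Y$ and is an isomorphism over $Y^\circ$. Put $N=q_0^*\Lambda_0-q_n^*\Lambda_n$ and write
\[
P=q_n^*\Lambda_n=K_W+S_W+\Gamma+\Gamma',
\]
where $\Gamma$ is reduced, $\Gamma'$ has coefficients less than $1$, and $S_W,\Gamma,\Gamma'$ have no common components.

Every stratum of $S_W+\Gamma$ meets $q_n^{-1}(Y^\circ)$. Hence $N$ shares no component with $S_W+\Gamma$, and $y$ does not vanish identically on any stratum of $\Gamma$. Define the Cartier divisor
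\[
F=mq_0^*\Lambda_0-\lfloor mN+\Gamma'\rfloor,\quad\text{so that}\quad F-S_W=K_W+\Gamma+\{mN+\Gamma'\}+(m-1)P.
\]
By Theorem~\ref{thm:torsion}, multiplication by $y$ is injective on $H^1(W,F-S_W)$. This map factors through $H^1(W,F-S_W)\to H^1(W,F)$, because $\Div(y)\ge S_W$. Therefore
\[
H^0(W,F)\longrightarrow H^0(S_W,F|_{S_W})
\]
is surjective.

By Step 3, the pullback of $mD$ to $S_W$ is an integral divisor which is at least $mN|_{S_W}$. As all supports are snc, it is at least
\[
\lceil mN\rceil|_{S_W}\ge\lfloor mN+\Gamma'\rfloor|_{S_W}.
\]
So $s$ is a section of $F|_{S_W}$, and it lifts to a section of $F$.

Finally, let $E\ne S$ be a prime divisor on $Y$. The coefficient of its strict transform in $mN+\Gamma'$ is $0$ if it lies in $\Gamma$, and is $(m-1)\ord_EN+\ord_EB\ge0$ otherwise. Thus $q_{0*}F\le m\Lambda_0$, and the lift is a section of $L$ restricting to $s$.
\end{proof}

For $G=\sum G_j$ and a set $J$ of indices, put $G_J=\bigcap_{j\in J}G_j$, with $G_\emptyset=Y$.

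\begin{thm}\label{thm:basechange}
Let $T,T',Y$ be smooth pure-dimensional schemes of finite type over a subfield of $\CC$, with $T,T'$ affine and $Y$ projective over $T$. Let $G$ be a reduced snc divisor on $Y$. Let $T'\to T$ be a morphism such that each $G_J\times_TT'$ is empty or smooth of pure dimension $\dim Y-|J|+\dim T'-\dim T$. Then
\[
H^0(Y,L)\otimes_{\OO(T)}\OO(T')\longrightarrow H^0(Y\times_TT',L_{T'})
\]
is surjective for every $G$-adjoint line bundle $L$.
\end{thm}

\begin{proof}
We may work over $\CC$. Factor $T'\to T$ as its graph followed by the projection $T\times T'\to T$. The projection is flat, and $L$ pulls back to a $(G\times T')$-adjoint bundle on $Y\times T'$. So we may assume that $T'\subset T$ is closed. Working locally on $T$, we may assume that it is defined by $y_1,\dots,y_e$, where $e=\dim T-\dim T'$.

By hypothesis, at each point of $Y$ over $T'$, the functions $y_1,\dots,y_e$ and the equations of the $G_j$ through that point have independent differentials. This condition is open and $Y\to T$ is proper, so after shrinking $T$ it holds on all of $Y$. Then each $Y^{(i)}=(y_1=\dots=y_i=0)\subset Y$ is smooth, $Y^{(i+1)}+G|_{Y^{(i)}}$ is a reduced snc divisor on it, and $L|_{Y^{(i)}}$ is $G|_{Y^{(i)}}$-adjoint. Apply Theorem~\ref{thm:lifting} to the components of $Y^{(0)},\dots,Y^{(e-1)}$ in turn.
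\end{proof}

\section{Algebraization over a local base}\label{sec:algebraization}

\begin{prop}\label{prop:regular}
Let $R$ be a regular local $\Qq$-algebra, and let $X\subset\PP^d_R$ be a regular integral closed subscheme with normal bundle $\mathcal N$. Put $\omega_X=\det\mathcal N\otimes\OO_X(-d-1)$. Let $G$ be a reduced snc divisor on $X$, and let $L_1,\dots,L_r$ be $G$-adjoint of the same weight. Then $\bigoplus_{n\in\NN^r}H^0(X,L^n)$ is a finitely generated $R$-algebra.
\end{prop}

\begin{proof}
Let $c$ be the codimension of $X$. Cover $\PP^d_R$ by finitely many affine open sets, each of which either misses $X$ or carries functions $f_1,\dots,f_c$ defining $X$ and functions $g_j$ defining the $G_j$ in $X$.

The map $\Qq\to R$ is regular, so by Popescu's theorem \cite{Pop86}, $R$ is a filtered colimit of smooth $\Qq$-algebras $A$. We include in the system all localizations at elements that become units in $R$. By the limit arguments of \cite[\S8]{EGA}, our data descend to some $A$, and then by base change to all later ones. We obtain closed subschemes $G_{j,A}\subset Y_A\subset\PP^d_A$, an open cover on which they are defined by the $f_i$ and $g_j$, and globally generated bundles $\Mm_{i,A}$ that pull back to the factors $\Mm_i$ of the $L_i$.

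Call $A$ \emph{good} if it is a domain and each $G_{J,A}$, including $G_{\emptyset,A}=Y_A$, is empty or smooth over $\Qq$ of pure codimension $c+|J|$ in $\PP^d_A$. We claim that every such $A$ has a good localization.

Let $\mathfrak p\subset A$ be the preimage of the maximal ideal of $R$. A point $z\in G_{J,A}$ over $\mathfrak p$ is the image of a point $x\in G_J$. The $c+|J|$ equations of $G_J$ are linearly independent in $\fm_x/\fm_x^2$, where $\fm_x$ is the maximal ideal of $\PP^d_R$ at $x$. Hence they are linearly independent in $\fm_z/\fm_z^2$. Since $\PP^d_A$ is regular, $G_{J,A}$ is regular of codimension $c+|J|$ at $z$, and so it is smooth over $\Qq$ there. The points of $G_{J,A}$ where this fails form a closed set, whose image in $\Spec A$ is closed and misses $\mathfrak p$. Inverting an element outside $\mathfrak p$ proves the claim.

Fix a good $A$, and put $Y=Y_A$. The conormal bundle of $Y$ has the local bases $f_1,\dots,f_c$, so it pulls back to that of $X$. Thus $\omega_{Y/A}$ pulls back to $\omega_X$. As $\omega_{Y/A}$ differs from $\omega_Y$ by a line bundle from $\Spec A$, each $L_i$ is the pullback of a $G_A$-adjoint bundle $L_{i,A}$ of the same weight.

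Let $n\ne0$ and $s\in H^0(X,L^n)$. Then $s$ comes from $H^0(Y_{A'},L^n_{A'})$ for some good $A'$ with $A\to A'\to R$. Since $A$ and $A'$ are both good, Theorem~\ref{thm:basechange} applies to $\Spec A'\to\Spec A$. So $s$ is an $R$-linear combination of sections from $Y$. We conclude that
\[
\Big(\bigoplus_nH^0(Y,L_A^n)\Big)\otimes_AR\longrightarrow\bigoplus_nH^0(X,L^n)
\]
is surjective in every non-zero degree. The source is finitely generated by Lemma~\ref{lem:complexfg}, and $H^0(X,\OO_X)$ is a finite $R$-module.
\end{proof}

\begin{prop}\label{prop:local}
In the setting of Theorem~\ref{thm:fg}, assume that $U$ is the spectrum of a local ring $\OO$. Put $D_i=m(K_X+\Delta_i+M_i)$ with $m$ sufficiently divisible. Then $\bigoplus_{n\in\NN^r}H^0(X,D(n))$ is a finitely generated $\OO$-algebra.
\end{prop}

\begin{proof}
Take a log resolution of $(X,\sum\Delta_i)$, and replace each $\Delta_i$ by the sum of its strict transform and the reduced exceptional divisor. This adds an effective exceptional divisor to the pullback of $D_i$, so the ring is unchanged. We may thus assume that $X$ is regular and that the $\OO_X(D_i)$ are $G$-adjoint of weight $m$ for one snc divisor $G$.

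Finite generation descends along the faithfully flat map $\OO\to\widehat\OO$. This map is regular because $\OO$ is excellent, so $\widehat X=X\times_\OO\widehat\OO$ is regular and $G$ remains snc. By Cohen's theorem, $\widehat\OO$ is a quotient of some $R=k[[x_1,\dots,x_n]]$. Each connected component of $\widehat X$ embeds in some $\PP^d_R$.

The formation of $\pi^!$ commutes with completion of the base, and a dualizing complex on $\widehat\OO$ is unique up to shift. So on each component, $\omega_X$ pulls back to $\det\mathcal N\otimes\OO(-d-1)$. Apply Proposition~\ref{prop:regular}.
\end{proof}

\section{From local rings to an arbitrary base}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Put $\Lambda_i=K_X+\Delta_i+M_i$. Add an ample$/U$ divisor $\Lambda_0=K_X+\Delta_1+M_0$ with $M_0$ ample$/U$, and write $\Lambda(t)=\sum_{i=0}^rt_i\Lambda_i$. The required algebra is a quotient of the algebra formed from $\Lambda_0,\dots,\Lambda_r$. It suffices to prove that the latter is finitely generated near each $u\in\pi(X)$.

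By Proposition~\ref{prop:local}, Lemma~\ref{lem:chambers} applies to the $m\Lambda_i$ over $\Spec\OO_{U,u}$. The cone $\Cc$ depends only on the generic fiber, so $\pi_*\OO_X(\lfloor\Lambda(n)\rfloor)=0$ for $n\notin\Cc$. Since $\Lambda_0$ is ample, $\Cc$ has dimension $r+1$, and $\Lambda(t)$ is big at its interior points. So $\Cc$ is covered by finitely many cones $\tau$ to which Lemma~\ref{lem:chambers}(3) applies.

For each such $\tau$ we have projective birational morphisms $p\colon W\to X$ and $q\colon W\to X_\tau$ of normal schemes over $\OO_{U,u}$, with
\begin{equation}\label{eq:certificate}
p^*\Lambda(t)=q^*\Lambda_\tau(t)+N_\tau(t)\qquad(t\in\tau).
\end{equation}
Here $\Lambda_\tau(t)$ is semi-ample, $N_\tau(t)$ is effective and $q$-exceptional, and both are linear in $t$. These conditions need only be checked on the finitely many rays of $\tau$. Hence the morphisms and \eqref{eq:certificate} spread out, with the same properties, over an affine neighborhood of $u$. Replace $U$ by this neighborhood.

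By \eqref{eq:certificate}, a rational function $h$ satisfies $\Div h+\Lambda(n)\ge0$ if and only if $\Div h+\Lambda_\tau(n)\ge0$, for every $n\in\tau\cap\NN^{r+1}$. Choose integral generators $n_0,\dots,n_r$ of the rays of $\tau$ such that the $\Lambda_\tau(n_i)$ are Cartier and globally generated. The monoid $\tau\cap\NN^{r+1}$ is a finite union of translates of $\sum\NN n_i$. For every coherent sheaf $\mathcal F$ on $X_\tau$, the module
\[
\bigoplus_{k\in\NN^{r+1}}H^0\Big(X_\tau,\mathcal F\otimes\OO\Big(\sum k_i\Lambda_\tau(n_i)\Big)\Big)
\]
is finite over the symmetric algebra of $\bigoplus_iH^0(X_\tau,\Lambda_\tau(n_i))$. So the part of our algebra with degrees in $\tau$ is finitely generated. There are finitely many $\tau$, and the theorem follows.
\end{proof}

\begin{rem}\label{rem:generators}
Let $(X,B)/U$ be lc. The boundaries $\Delta$ supported on $\Supp B$ for which $(X,\Delta)$ is an lc pair form a rational polytope, as one sees on a log resolution. So $B$ is a convex combination of rational boundaries $\Delta_1,\dots,\Delta_k$ with $(X,\Delta_i)$ lc. Also, a large multiple of an ample$/U$ Cartier divisor has the form $K_X+\Delta_1+M$ with $M$ ample$/U$.

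Hence, for any ample$/U$ Cartier divisors $H_1,\dots,H_e$, Theorem~\ref{thm:fg} shows that Lemma~\ref{lem:chambers} applies to suitable multiples of
\[
K_X+\Delta_1,\dots,K_X+\Delta_k,\ H_1,\dots,H_e.
\]
We rescale the coordinates so that $D(t)$ denotes a combination of these divisors themselves.
\end{rem}

\begin{prop}\label{prop:abundance}
Let $(X,B)/U$ be lc.
\begin{enumerate}
\item Let $A$ be zero or an ample$/U$ $\Rr$-divisor. If $K_X+B+A$ is nef$/U$, then it is semi-ample$/U$.
\item If $X\to U$ is a contraction and $-(K_X+B)$ is ample$/U$, then every $\Rr$-Cartier divisor $G\equiv_U0$ satisfies $G\sim_{\Rr,U}0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Use Remark~\ref{rem:generators} with $e\ge1$ and with $A$ a non-negative combination of the $H_j$. Then $K_X+B+A=D(t)$ for some $t$, and $D(t)+\epsilon H_1$ is ample$/U$ for all $\epsilon>0$. The cone $\Cc$ is closed and $N$ is continuous on it. By Lemma~\ref{lem:chambers}(1), $t\in\Cc$ and $N(t)=0$, so $D(t)$ is semi-ample$/U$.

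(2) Apply (1) with $A=G-(K_X+B)$. Then $G$ is a positive combination of relatively globally generated Cartier divisors. Each of them is numerically trivial over $U$, so it is pulled back from $U$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

It remains to prove Theorem~\ref{thm:main}. A subscript $i$ on a divisor denotes its pushforward to $X_i$.

\begin{prop}\label{prop:scaling}
Let $(X,B)/U$ be lc, and let $H_1,\dots,H_\rho$, $\rho\geq 1$, be ample$/U$ Cartier divisors whose classes form a basis of $N^1(X/U)_\Rr$. Then there are a positive combination $A$ of the $H_j$, numbers $0\le t_\ell<\dots<t_1<t_0=\infty$, birational maps $\phi_i\colon X\dashrightarrow X_i$, and contractions $X_i\to Z_i$ over $U$, for $0\le i<\ell$, with $X_0=X$ and the following properties.
\begin{enumerate}
\item The map $\phi_i$ is $(K_X+B)$-negative, and each $\phi_{i*}H_j$ is $\Qq$-Cartier. The divisor $K_{X_i}+B_i+t_{i+1}A_i$ is semi-ample$/U$ and $\Rr$-linearly trivial over $Z_i$.
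\item If $t_{i+1}>0$, then $-(K_{X_i}+B_i)$ is ample$/Z_i$, and the $\phi_{i*}H_j$ span a subspace of dimension at most $1$ in $N^1(X_i/Z_i)_\Rr$.
\item If $i<\ell-1$, then $X_i\to Z_i$ is birational, the induced map $X_{i+1}\to Z_i$ is a small morphism, and $K_{X_{i+1}}+B_{i+1}$ is ample$/Z_i$.
\item If $t_\ell>0$, then the generic fiber of $X_{\ell-1}\to Z_{\ell-1}$ has positive dimension.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Remark~\ref{rem:generators}, and write $B=\sum b_i\Delta_i$. For each cone $\tau$ of the fan, consider the affine subspace
\[
\Pi_\tau=\{x\in\Rr^\rho:(b,x)\in\Span\tau\}.
\]
Choose $a\in\Rr^\rho_{>0}$ outside the linear span of every non-empty $\Pi_\tau$ of codimension at least $2$, and not parallel to any $\Pi_\tau$ of codimension $1$. Put $A=\sum a_jH_j$ and $\gamma(t)=(b,ta)$, so that $D(\gamma(t))=K_X+B+tA$. If $\gamma(t)\in\tau$ for some $t>0$, then $\Pi_\tau$ has codimension at most $1$. If this happens for two positive values of $t$, then $\Pi_\tau=\Rr^\rho$.

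Let $t_\ell$ be the least $t\ge0$ with $\gamma(t)\in\Cc$. Then $K_X+B+tA$ is big for $t>t_\ell$, and it is not big for $t=t_\ell$ if $t_\ell>0$. Subdivide $(t_\ell,\infty)$ so that $\gamma((t_{i+1},t_i))\subset\tau_i^\circ$ for cones $\tau_i$. Let $\sigma_i$ be the cone with $\gamma(t_{i+1})\in\sigma_i^\circ$. It is a face of $\tau_i$, and also of $\tau_{i+1}$ if $i<\ell-1$. Put $X_i=X_{\tau_i}$ and $Z_i=X_{\sigma_i}$. Then $X_0=X$, since $K_X+B+tA$ is ample for $t\gg0$.

(1) As $\Pi_{\tau_i}=\Rr^\rho$, Lemma~\ref{lem:chambers}(3) shows that $K_{X_i}+B_i$ and all $\phi_{i*}H_j$ are $\Rr$-Cartier. The last sentence of (1) is Lemma~\ref{lem:chambers}(2). Write $q=q_{\tau_i}$. By the negativity lemma, $F=q^*A_i-p^*A$ is effective and $q$-exceptional. For $t\in(t_{i+1},t_i)$,
\[
p^*(K_X+B)-q^*(K_{X_i}+B_i)=N(\gamma(t))+tF\ge tF.
\]
Let $E\subset W$ be the strict transform of a divisor contracted by $\phi_i$. The generic fiber of $E\to q(E)$ has positive dimension, and $-F\equiv p^*A$ is big on it. So $E\subset\Supp F$, and $\phi_i$ is $(K_X+B)$-negative.

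(2) The divisor $K_{X_i}+B_i+tA_i$ is ample for $t\in(t_{i+1},t_i)$, and it is trivial over $Z_i$ for $t=t_{i+1}$. So $A_i$ and $-(K_{X_i}+B_i)\sim_{\Rr,Z_i}t_{i+1}A_i$ are ample$/Z_i$. If $x$ is parallel to $\Pi_{\sigma_i}$, then $(0,x)\in\Span\sigma_i$, so $\sum x_j\phi_{i*}H_j$ is trivial over $Z_i$. Such $x$ form a subspace of codimension at most $1$.

(3) Both $X_i\to Z_i$ and $X_{i+1}\to Z_i$ are birational by Lemma~\ref{lem:chambers}(3). The argument of (2) shows that $-A_{i+1}$ and $K_{X_{i+1}}+B_{i+1}$ are ample$/Z_i$. Suppose that $X_{i+1}\to Z_i$ contracts a prime divisor, with strict transform $E\subset W$. On the generic fiber of $E$ over its image in $Z_i$, the pullback of $-A_{i+1}$ is big. But the pullback of $A_{i+1}$ is the sum of $p^*A$ and an effective divisor not containing $E$, so it is pseudo-effective on that fiber. This is a contradiction.

(4) Otherwise $X_{\ell-1}\to Z_{\ell-1}$ would be birational, and $K_X+B+t_\ell A$ would be big.
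\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:abundance}(1). If $\rho(X/U)=0$, then $(X,B)$ is its own good minimal model, so we assume that $\rho(X/U)\ge1$.

We prove the existence statement. Among all $(K_X+B)$-negative maps $X\dashrightarrow X'$ over $U$, take those that contract the largest number of divisors, and among these take one with $\rho(X'/U)$ largest. This is possible by Lemma~\ref{lem:picard}. Replace $X$ by $X'$. If now $\rho(X/U)=0$ we are done. Otherwise apply Proposition~\ref{prop:scaling}.

If $t_\ell=0$, then $X_{\ell-1}$ is a good minimal model. Suppose that $t_\ell>0$. By maximality, $\phi=\phi_{\ell-1}$ is an isomorphism in codimension one and $\rho(X_{\ell-1}/U)\le\rho(X/U)$. Let $H$ be a combination of the $H_j$ with $\phi_*H\equiv_U0$. On a common resolution, $p^*H-q^*\phi_*H$ is $p$-exceptional and $p$-numerically trivial, so $H\equiv_U0$. Hence the $\phi_*H_j$ form a basis of $N^1(X_{\ell-1}/U)_\Rr$. By Proposition~\ref{prop:scaling}(2) and (4), $X_{\ell-1}\to Z_{\ell-1}$ is a Mori fiber space.

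For (2), apply Proposition~\ref{prop:scaling} to the original $\Qq$-factorial $X$. Let $G\equiv_U0$ be an $\Rr$-divisor on $X$. We claim that each $G_i$ is $\Rr$-Cartier and numerically trivial over $U$. If this holds for some $i<\ell-1$, then Proposition~\ref{prop:abundance}(2), over the base $Z_i$, shows that $G_i$ is the pullback of an $\Rr$-Cartier divisor on $Z_i$. As $X_{i+1}\to Z_i$ is small, $G_{i+1}$ is the pullback of the same divisor. This proves the claim.

Every divisor on $X_i$ is the pushforward of a divisor $G+\sum x_jH_j$ with $G\equiv_U0$. So $X_i$ is $\Qq$-factorial, and $\rho(X_i/Z_i)\le1$ whenever $t_{i+1}>0$.

Let $i<\ell-1$. If $X_i\to Z_i$ is an isomorphism, so is $X_{i+1}\to Z_i$, and we omit this step. If it is small and not an isomorphism, then $X_i\dashrightarrow X_{i+1}$ is a flip. If it contracts a divisor $E$, then any divisor on $X_i$ becomes numerically trivial over $Z_i$ after adding a multiple of $E$. In that case $Z_i$ is $\Qq$-factorial by Proposition~\ref{prop:abundance}(2), and $X_{i+1}=Z_i$. By Proposition~\ref{prop:scaling}(1), these steps form an MMP with scaling of $A$. It ends with a good minimal model if $t_\ell=0$, and with a Mori fiber space otherwise.
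\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Log canonical flips}

\begin{cor}
Let $(X,B)$ be an lc pair, and let $X\to Z$ be a small birational contraction onto a base such that $-(K_X+B)$ is ample$/Z$. Then its flip exists.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, there is a good minimal model $(X',B')$ over $Z$. Let $X'\to X^+$ be the contraction over $Z$ defined by $K_{X'}+B'$. The map $X\dashrightarrow X^+$ extracts no divisor, so $X^+\to Z$ is small, and $K_{X^+}+B^+$ is ample$/Z$.
\end{proof}

\subsection{Proper morphisms and Noetherian bases}

For abundance itself, projectivity can be dropped, and so can excellence and the dualizing complex.

\begin{cor}\label{cor:proper}
Let $(X,B)$ be an lc pair that is proper over a base $U$. If $K_X+B$ is nef$/U$, then it is semi-ample$/U$.
\end{cor}

\begin{proof}
By Chow's lemma there is a log resolution $W\to X$ with $W$ projective over $U$. Let $B_W$ be the sum of the strict transform of $B$ and the reduced exceptional divisor. Since $K_W+B_W$ is pseudo-effective$/U$, it has a good minimal model $(W',B')$. On a common resolution, with maps $p$ to $X$ and $q$ to $W'$,
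\[
p^*(K_X+B)+F=q^*(K_{W'}+B')+E,
\]
where $F\ge0$ is $p$-exceptional and $E\ge0$ is $q$-exceptional. The negativity lemma, applied to $p$ and to $q$, gives $E=F$. So $p^*(K_X+B)$ is a positive combination of relatively globally generated Cartier divisors. Each of them is numerically trivial over $X$, so the morphism it defines factors through $X$.
\end{proof}

\begin{cor}
Let $U$ be any Noetherian $\Qq$-scheme, let $X\to U$ be proper, and let $L$ be a nef$/U$ line bundle. Assume that for each closed point $u\in U$, every connected component of $X\times_U\Spec\widehat\OO_{U,u}$ underlies an lc pair whose log canonical divisor is $\Rr$-linearly equivalent to the pullback of $L$. Then some positive power of $L$ is globally generated over $U$.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:proper}, $L$ is semi-ample over $\widehat\OO_{U,u}$. As $L$ is integral, the coefficients in the definition can be taken rational, so a power of $L$ is globally generated there. By faithful flatness and properness, it is globally generated over a neighborhood of $u$. Finitely many such neighborhoods cover $U$.
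\end{proof}

\subsection{Mixed characteristic away from finitely many primes}

\begin{cor}
Let $U$ be a Noetherian excellent scheme with a dualizing complex and arbitrary residue characteristics. Let $(X,B)$ be an lc pair that is projective over $U$ and whose function field has characteristic zero. If $K_X+B$ is pseudo-effective$/U$ (resp.\ nef$/U$), then for some integer $N>0$ it has a good minimal model (resp.\ is semi-ample) over $U[1/N]$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} over the base $U\times\Spec\Qq=\varprojlim_NU[1/N]$. The model, the comparison of pullbacks on a common normal model, and the expression in globally generated divisors are finite data. They therefore spread out over some $U[1/N]$.
\end{proof}

\section{Final remarks}\label{sec:remarks}

\begin{rem}
Algebraization raises the dimension, so our proof uses Theorem~\ref{thm:complex} in all dimensions. Unlike the theorem of \cite{Liu26}, our reduction does not proceed one dimension at a time.
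\end{rem}

\begin{rem}
We do not prove termination of arbitrary sequences of flips. Over $\CC$, this is known for projective klt pairs with big boundary \cite{Has26}. We also do not treat semi-log canonical pairs, or bases of positive or mixed characteristic beyond the last corollary.
\end{rem}

\begin{thebibliography}{ELMNP06}

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon, and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[CP26]{CP26} J. Cao and M. P\u{a}un, \emph{Human variations on AI mathematics}, arXiv:2611.03225.

\bibitem[CL13]{CL13} A. Corti and V. Lazi\'c, \emph{New outlook on the minimal model program, II}, Math. Ann. \textbf{356} (2013), 617--633.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

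\bibitem[ELMNP06]{ELMNP06} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, and M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier \textbf{56} (2006), 1701--1734.

\bibitem[EH24]{EH24} M. Enokizono and K. Hashizume, \emph{Minimal model program for log canonical pairs on complex analytic spaces}, arXiv:2404.05126.

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem[Fuj25]{Fuj25} O. Fujino, \emph{On finiteness of relative log pluricanonical representations}, preprint, 2025.

\bibitem[Gow05]{Gow05} R. A. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4805--4812.

\bibitem[HMX18]{HMX18} C. D. Hacon, J. M\textsuperscript{c}Kernan, and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018), 865--901.

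\bibitem[Has26]{Has26} K. Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

\bibitem[HH20]{HH20} K. Hashizume and Z. Hu, \emph{On minimal model theory for log abundant lc pairs}, J. Reine Angew. Math. \textbf{767} (2020), 109--159.

\bibitem[HJL26]{HJL26} Z. Hu, Y. Ji, and K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem[HL26]{HL26} Z. Hu and K. Liu, \emph{Good minimal models and termination with scaling for compact K\"ahler pairs}, arXiv:2611.41013.

\bibitem[KKL16]{KKL16} A.-S. Kaloghiros, A. K\"uronya, and V. Lazi\'c, \emph{Finite generation and geography of models}, Adv. Stud. Pure Math. \textbf{70} (2016), 215--245.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KNX18]{KNX18} J. Koll\'ar, J. Nicaise, and C. Xu, \emph{Semi-stable extensions over 1-dimensional bases}, Acta Math. Sin. (Engl. Ser.) \textbf{34} (2018), 103--113.

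\bibitem[Liu26]{Liu26} J. Liu, \emph{Nonvanishing implies abundance}, arXiv preprint, October 2026.

\bibitem[LM22]{LM22} S. Lyu and T. Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

\bibitem[Nak86]{Nak86} N. Nakayama, \emph{Invariance of the plurigenera of algebraic varieties under minimal model conjectures}, Topology \textbf{25} (1986), 237--251.

\bibitem[Ope26]{Ope26} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem[Pop86]{Pop86} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem[Tem08]{Tem08} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[Tem18]{Tem18} M. Temkin, \emph{Functorial desingularization over $\Qq$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

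\end{thebibliography}

\end{document}
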